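# The 1/N expansion of classical O(N) vector models in the ordered phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $O(N)$ vector model on $\mathbb Z^d$, $d\ge3$, at inverse temperature $N\beta$. We prove that the $1/N$ expansions of the spontaneous magnetization and of the spin correlations are asymptotic to all orders, for every $\beta$ above the critical value $W$ of the spherical model. This complements Kupiainen's theorem of 1980, which covers $\beta<W$. The error bounds are uniform in the positions of the spins and remain effective as long as $\beta-W\gg N^{-1/3}$. We also improve the Fröhlich–Simon–Spencer bound on the critical point by the $1/N$ correction that the formal expansion predicts. The proof builds on the combination of infrared bounds and integration by parts that Giuliani and Ott used at low temperature and fixed $N$.

## 1. Introduction

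Stanley [St] observed in 1968 that the classical $O(N)$ vector model approaches the solvable spherical model as $N\to\infty$; see Kac and Thompson [KT] for the convergence of the free energy. The corrections form a series in $1/N$. It has been a standard tool since the early seventies [Ma, BW], because it does not require the temperature to be large or small. In 1980 Kupiainen [Ku] proved that this series is asymptotic at all temperatures above the critical temperature of the spherical model. Below that temperature the symmetry is broken and there are $N-1$ massless modes. To our knowledge, the validity of the expansion in this phase has remained open. We prove it here, in every dimension $d\ge3$ and at every temperature below the spherical critical one.

The later all-order results that we know concern massive theories. They include Borel summability at high temperature [FMR] and an expansion of the two-dimensional linear sigma model based on Dyson–Schwinger equations [SZZ]. In the ordered phase, the large-$N$ literature addresses the limit itself: see [Sh] for correlation functions, [AK] for Gaussian free field limits, and [JHL] for quantitative Gaussian limits in periodic boxes. At fixed $N$ and very low temperature one has Balaban's renormalization group [Ba] and the asymptotic expansion of Giuliani and Ott [GO]. These do not apply to our problem. The product of $N$ and the temperature is now of order one, so each coefficient in $1/N$ resums infinitely many low-temperature terms.

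Our starting point is the idea of [GO], which goes back to [BFLLS] for the rotator model. The infrared bound gives a priori moment estimates. One then integrates by parts in a single angle, and reaches the other components through the unbroken $O(N-1)$ symmetry. At large $N$ this angle is small throughout the ordered phase. The new difficulty is that the longitudinal component depends on all $N-1$ transverse ones, whose combined effect is not small. We show that the constraint $|S_x|=1$ yields a second integration-by-parts formula, for the longitudinal component. Its linear part is the generator of a random walk, and can therefore be inverted on bounded functions. This inversion performs the resummation.

Inside the critical window our results are partial. We obtain the predicted shift of the critical point as a one-sided bound only, and we prove nothing about critical exponents at fixed $N$.

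### 1.1. The model and the infrared bound

Let $d\ge3$. On a discrete torus, consider unit vectors $S_x\in\mathbb R^N$ with weight
$$\exp\Big(N\beta\sum_{\{x,y\}:\,x\sim y}S_x\cdot S_y+h\sum_xS^N_x\Big)$$
relative to the uniform measure. We use the state $\langle\cdot\rangle$ of [GO, Section 1.2]. It is obtained by taking any infinite volume limit point at fixed $h>0$, and then any limit point as $h\downarrow0$ along values at which the pressure is differentiable.

This is a zero-field Gibbs state. It is invariant under the lattice symmetries and under $O(N-1)$ acting on the first $N-1$ components. The number $\langle S_0^N\rangle\ge0$ is the spontaneous magnetization. Set
$$\phi=\sqrt{N\beta}\,S,\qquad G=(-\Delta)^{-1},\qquad W=G(0),\qquad t=\beta-W .$$

**Proposition 1.1** ([FSS]; in this form, [GO, Proposition 1.2]). *For every finitely supported $f:\mathbb Z^d\to\mathbb R^N$,*
$$\big\langle e^{\sum_xf_x\cdot(\phi_x-\langle\phi_x\rangle)}\big\rangle\le e^{\frac12(f,Gf)}.\tag{1.1}$$

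In particular $\langle S_0^N\rangle^2\ge t/\beta$, so the model is ordered for $\beta>W$.

### 1.2. Main results

**Theorem 1.2.** *For all integers $n,m\ge0$ there is $C=C(d,n,m)$ with the following property. Let $F$ be a product of at most $m$ factors, each of the form $S^N_x$, $S_x\cdot S_y$, or $\phi^a_x$ with $a\le m$. For every $\beta>W$ there are numbers $f_0,\dots,f_n$, depending only on $F,\beta,d$, such that for all $N\ge m+3$*
$$\Big|\langle F\rangle-\sum_{j=0}^nf_jN^{-j}\Big|\le\frac{C}{\big(N\min\{t,1\}^3\big)^{n+1}} .$$
*The coefficients are given by a finite recursion.*

To write the first correction, let $\int dp$ be the normalized integral over $[-\pi,\pi]^d$, and let $\varepsilon(p)=2\sum_i(1-\cos p_i)$. For $t\ge0$ put
$$\hat B(p)=\int\frac{dk}{\varepsilon(k)\varepsilon(p-k)},\qquad \mathcal D_t(p)=\frac{2\varepsilon(p)}{2t+\varepsilon(p)\hat B(p)},$$
$$\Sigma_t(p)=\int\mathcal D_t(k)\Big[\frac1{\varepsilon(p-k)}-\frac1{\varepsilon(k)}\Big]dk,\qquad \gamma(t)=\int\frac{t\,\mathcal D_t(p)+\Sigma_t(p)}{\varepsilon(p)^2}\,dp .$$
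Since $\hat B\ge W/(4d)$, the function $\mathcal D_t$ is bounded and $\Sigma_t$ is continuous.

**Corollary 1.3.** *For fixed $\beta>W$, as $N\to\infty$,*
$$\langle S^N_0\rangle^2=\frac1\beta\Big(t+\frac{\gamma(t)}N\Big)+O(N^{-2}).$$

For large $t$ one finds $\gamma(t)=W+\big(\frac{W^2}2-\frac W{2d}\big)t^{-1}+o(t^{-1})$, in agreement with the second order low-temperature formula of [GO].

The proof also gives the joint limit of the transverse and longitudinal fluctuations. For the transverse part compare [AK, JHL].

**Corollary 1.4.** *Fix $\beta>W$ and $m$. As $N\to\infty$, the fields $\phi^1,\dots,\phi^m$ and $\phi^N-\langle\phi^N_0\rangle$ converge, in law and in moments, to independent centred Gaussian fields. The first $m$ have covariance $G$. The last has spectral density $\hat B/(2t+\varepsilon\hat B)$.*

The formal expansion places the critical point at $W-\gamma(0)/N+o(1/N)$; see for instance [OM]. Our last result shows that order persists down to this value.

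**Theorem 1.5.** *One has $0<\gamma(0)<\infty$. If $\beta=\beta_N=W+O(1/N)$, then*
$$\langle S_0^N\rangle^2\ge\frac1\beta\Big(\beta-W+\frac{\gamma(0)}N\Big)-o(1/N).$$
*In particular, for every $\gamma'<\gamma(0)$ and all large $N$, the spontaneous magnetization is positive at every $\beta\ge W-\gamma'/N$.*

### 1.3. Organization of the paper

Section 2 fixes the notation. Section 3 introduces the coordinates and the formal series. Section 4 derives a priori estimates from (1.1), and Section 5 proves the two integration-by-parts formulas. In Section 6 we first compute the magnetization to first order and then prove Theorem 1.2. Section 7 treats the critical point. Appendix A contains the Gaussian estimates, and Appendix B the bounds on $\gamma(0)$.

## 2. Notations

A bond is a pair $b=(x,y)$ with $y-x$ a positive coordinate vector, and $\nabla_bf=f_y-f_x$. We write $e$ for a unit lattice vector and $D=-\Delta$, so that $(f,Df')=\sum_b\nabla_bf\,\nabla_bf'$. Translation invariant operators are identified with their kernels, and $f(x)=\int e^{ipx}\hat f(p)\,dp$. Thus $\hat B$ is the transform of $B(x)=G(x)^2$. We recall from [LL, Section 4.3] that
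$$|\nabla^iG(x)|\le C(1+|x|)^{2-d-i},\qquad i=0,1,2.\tag{2.1}$$

For a random variable $X$, the notation $X=O(\rho)$ means that $\|X\|_q\le C\rho$ for every finite $q$. Constants may depend on $d$, on $q$, and on the orders and degrees involved. Unless $\beta$ is declared fixed, they do not depend on $\beta$. They never depend on $N$ or on the positions of the sites. These bounds can be multiplied, by Hölder's inequality, and are preserved by conditional expectations.

A *polynomial* is a possibly infinite linear combination of monomials of bounded degree, with absolutely summable coefficients. Its norm $\|A\|$ is the sum of the absolute values of the coefficients. If the variables are $O(1)$, then $A=O(\|A\|)$. The symbol $\partial_x$ denotes the derivative of a polynomial in its variable at $x$.

In Sections 3–6 we assume $Nt\ge1$, except in the last paragraph of the proof of Theorem 1.2.

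## 3. Gaussian coordinates and the formal 1/N expansion

### 3.1. Coordinates

Define
$$\lambda=\langle(\phi_0^N)^2\rangle^{1/2},\qquad g=\frac1\lambda,\qquad s=\frac{\lambda^2}{N-1},\qquad\Gamma(x)=\langle\phi_0^1\phi^1_x\rangle .$$
The constraint $|\phi_x|^2=N\beta$ and the bound $\Gamma(0)\le W$ give
$$s=\frac{N\beta}{N-1}-\Gamma(0)\ge t,\qquad\lambda^2\ge Nt\ge1.\tag{3.1}$$
We first expand in $g$, treating $s$ as a parameter, and determine $s$ at the end.

Our longitudinal variable is
$$\psi_x=\frac g2\big((\phi_x^N)^2-\lambda^2\big)=-\frac g2\sum_{a=1}^{N-1}\big((\phi^a_x)^2-\Gamma(0)\big).\tag{3.2}$$
It has mean zero and is invariant under $O(N-1)$.

As in [GO], write $(\phi^1_x,\phi^N_x)=r_x(\sin\theta_x,\cos\theta_x)$ with $\theta_x\in(-\pi,\pi]$. Let $\mathcal G$ be the $\sigma$-algebra generated by $\phi^2,\dots,\phi^{N-1}$, and let $\mathsf E$ be the conditional expectation given $\mathcal G$. Fix a smooth, odd, $2\pi$-periodic function $\Theta$ that is nonnegative on $[0,\pi]$ and equals $\theta$ for $|\theta|\le1$. Put
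$$u_x=\lambda\,\Theta(\theta_x),\qquad\zeta_x=\frac g2(r_x^2-\lambda^2).$$
The field $\zeta$ is $\mathcal G$-measurable. When $|\theta_x|\le1$,
$$\phi^1_x=\sqrt{1+2g\zeta_x}\;\frac{\sin(gu_x)}g,\qquad\psi_x=\zeta_x-\frac g2(\phi_x^1)^2.\tag{3.3}$$

Given $\mathcal G$, the angles form a rotator model with couplings $r_xr_y$. For small angles, the energy of $b=(x,y)$ is $\frac12(\nabla_bu)^2+U_b$, where
$$U_b=\sqrt{(1+2g\zeta_x)(1+2g\zeta_y)}\;\frac{1-\cos(g\nabla_bu)}{g^2}-\frac12(\nabla_bu)^2 .\tag{3.4}$$
We regard $U_b$ as a formal series in $g$. Its first term is $\frac g2(\zeta_x+\zeta_y)(\nabla_bu)^2$. We write $V_b=\sum_{i\ge1}g^iV_{b,i}$ for its derivative with respect to $\nabla_bu$.

### 3.2. Formal integration of one transverse component

Let $\Phi$ be the Gaussian expectation over $u$ with covariance $G$, with $\zeta$ held fixed. Semicolons denote cumulants. For a monomial $F$ in $u$, define
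$$[F]=\sum_{k\ge0}\frac{(-1)^k}{k!}\sum_{b_1,\dots,b_k}\Phi(F;U_{b_1};\dots;U_{b_k})=\sum_{j\ge0}g^j[F]_j .\tag{3.5}$$
By Lemma A.1, $[F]_j$ is a polynomial in $\zeta$ with $\|[F]_j\|\le C$. We extend $[\,\cdot\,]$ linearly over polynomials in $\zeta$.

Let $A$ be a polynomial in $(\phi^1,\psi)$. Substitute (3.3), expand in $g$, and apply (3.5). This gives a series $\sum_jg^j(\mathcal K_jA)(\zeta)$. By renaming its variables, we may also view $\mathcal K_jA$ as a polynomial in $\psi$. Then $\mathcal K_0$ is the identity on polynomials in $\psi$ alone. Hence the relations
$$\sum_{i=0}^j\mathcal K_i\,\mathcal I_{j-i}A=\mathcal K_jA,\qquad j\ge0,\tag{3.6}$$
define polynomials $\mathcal I_jA$ in $\psi$ recursively. They say that $A$ and $\sum_jg^j\mathcal I_jA$ have the same formal conditional expectation.

The map $\mathcal I_0=\mathcal K_0$ is Gaussian integration over $\phi^1$ with covariance $G$. In general $\|\mathcal I_jA\|\le C\|A\|$. If $A$ is a monomial of degree $l$ in $\psi$, every monomial of $\mathcal I_jA$ has degree at most $l+j$, and this degree has the parity of $l+j$. The parity rule follows from the symmetry $(g,\zeta,\psi)\mapsto(-g,-\zeta,-\psi)$ of (3.3) and (3.4).

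We need one coefficient explicitly. Let
$$Y_x=(\phi_x^1)^2-W,\qquad J(x)=\sum_{y\sim x}\big(G(y)-G(x)\big)^2,\qquad K=2W\delta_0-J .$$

**Lemma 3.1.** *For a monomial $P$ in $\psi$,*
$$\mathcal I_0(Y_xP)=0,\qquad\mathcal I_1(Y_xP)=(K*\psi)_x\,P-\sum_yB(x-y)\,\partial_yP .$$

*Proof.* The first identity is $\Phi(u_x^2)=W$. It implies $\mathcal I_1(Y_xP)=\mathcal K_1(Y_xP)$. To first order in $g$, the substitution (3.3) turns $Y_xP$ into
$$\big(u_x^2-W+2g\zeta_xu_x^2\big)\Big(P(\zeta)-\frac g2\sum_yu_y^2\,\partial_yP(\zeta)\Big).$$
Now use $\Phi(u_x^2;u_y^2)=2B(x-y)$ and
$$[u_x^2]_1=-\sum_{b=(y,y')}(\zeta_y+\zeta_{y'})\big(\nabla_bG(x-\cdot)\big)^2=-(J*\zeta)_x.\qquad\square$$

### 3.3. The longitudinal resummation

We have $J\ge0$ and $\sum_xJ(x)=2\sum_b(\nabla_bG)^2=2W$. Thus $-K$ generates a random walk. For complex $s$ with $\operatorname{Re}s>0$, the kernel
$$\varrho_s=(2s+K)^{-1}=\sum_{k\ge0}\frac{J^{*k}}{(2s+2W)^{k+1}}$$
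is therefore holomorphic in $s$, with values in $\ell^1$. The product rule gives $DB=2G\,DG-J=K$. Consequently $G_s^\parallel:=\varrho_s*B$ has transform $\hat B/(2s+\varepsilon\hat B)$, whose modulus is at most $1/\varepsilon$. In summary,
$$\sum_x|\varrho_s(x)|\le\frac1{2\operatorname{Re}s},\qquad|G^\parallel_s(x)|\le W.\tag{3.7}$$

**Definition 3.2.** We define linear functionals $\omega_j=\omega_j(\,\cdot\,;s)$ on polynomials in $\psi$, by induction on $j$ and then on the degree. Set $\omega_j(1)=\delta_{j0}$. Write any other monomial as $\psi_xP$, with $x$ its lexicographically first site, and set
$$\begin{aligned}\omega_j(\psi_xP)={}&\sum_yG_s^\parallel(x-y)\,\omega_j(\partial_yP)\\&-\sum_{i=1}^j\sum_y\varrho_s(x-y)\Big[\omega_{j-i}\big(\mathcal I_{i+1}(Y_yP)\big)-\sum_{k=0}^{j-i}\omega_k(\mathcal I_{i+1}Y_y)\,\omega_{j-i-k}(P)\Big].\end{aligned}\tag{3.8}$$

The same induction, with (3.7), shows that $\omega_j(P;s)$ is holomorphic in $\operatorname{Re}s>0$ and that
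$$|\omega_j(P;s)|\le C\kappa^j\|P\|,\qquad\kappa:=1+\frac1{\operatorname{Re}s}.\tag{3.9}$$
By the parity rule for $\mathcal I$, the functional $\omega_j$ vanishes on a monomial unless its degree has the parity of $j$.

## 4. Applications of the infrared bound

Write $\mu=\langle\phi_0^N\rangle$ and $\chi_x=\phi^N_x-\mu$. For $b=(x,y)$, define the current
$$\mathsf j_b=g\,r_xr_y\sin(\theta_y-\theta_x).$$

**Lemma 4.1.** *The variables $\phi^a_x$ (for $a<N$), $\chi_x$, $\psi_x$, $\zeta_x$ and $u_x$ are $O(1)$, and $\chi_x=\psi_x+O(g)$. For every $n\ge0$,*
$$\Theta'(\theta_x)=1+O(g^{n+1}),\qquad \mathsf j_b=\nabla_bu+\sum_{i=1}^ng^iV_{b,i}+O(g^{n+1}).\tag{4.1}$$
*Likewise, the Taylor expansions to order $n$ in $g$ of (3.3), and of $g\phi_x^N=\sqrt{1+2g\psi_x}$, hold with errors $O(g^{n+1})$.*

*Proof.* By (1.1), $\phi^a_x$ and $\chi_x$ have Gaussian tails, uniformly in $N$ and $\beta$. Also $0\le\lambda^2-\mu^2\le W$, so $0\le\lambda-\mu\le Wg$. The claims on $\psi$ and $\zeta$ follow from
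$$\psi_x=(\phi^N_x-\lambda)+\frac g2(\phi_x^N-\lambda)^2,\qquad \zeta_x=\psi_x+\frac g2(\phi^1_x)^2.$$

Call $x$ good if $|\phi_x^1|+|\phi_x^N-\lambda|\le\lambda/10$. This fails with probability at most $Ce^{-c/g^2}$. At a good site we have $\phi^N_x>0$ and $|u_x|\le2|\phi_x^1|$, and each of $|\theta_x|$, $|2g\zeta_x|$, $|2g\psi_x|$ is at most $\frac12$.

When the sites involved are good, Taylor's theorem bounds each remainder by $g^{n+1}$ times a polynomial in $O(1)$ variables. All the quantities in the statement are $O(1/g)$. By Hölder's inequality, the complementary event therefore contributes less than any power of $g$. $\square$

The next lemma transfers the infrared bound from $\phi^1$ to the angle. It uses the Ising representation of [GO, Appendix B].

**Lemma 4.2.** *Let $\ell\ge1$, and let $w$ be supported in a ball of radius $3\ell$, with $|w|\le C\ell^{-d}$. For each $q<\infty$ there is $c_q>0$ such that, for all $n$,*
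$$\Big\|\sum_xw_xu_x\Big\|_q\le C\big(\ell^{-c_q}+g^{n}\big).$$

*Proof.* Multiply $u_x$ by a continuous function of $r_x$, with values in $[0,1]$, that vanishes for $r_x\le\lambda/2$ and equals one for $r_x\ge3\lambda/4$. Call the result $u'_x$. It equals $u_x$ at good sites. It is a continuous function of the spin, is odd in $\phi^1_x$, has the sign of $\phi_x^1$, and satisfies $|u'_x|\le C|\phi^1_x|$.

On a torus, condition on $|\phi^1|$ and on all the other components. The signs of $\phi^1$ then form a ferromagnetic Ising model, whose pair correlations are nonnegative by Griffiths' first inequality. Hence
$$0\le\langle u_x'u_y'\rangle\le C\langle\phi^1_x\phi^1_y\rangle,$$
and this inequality passes to the limit state. By (1.1) and (2.1),
$$\Big\|\sum_xw_xu_x'\Big\|_2^2\le C(|w|,G|w|)\le C\ell^{2-d}.$$
Since $\sum_xw_xu'_x=O(1)$, interpolation bounds its $L^q$ norm by $C\ell^{-c_q}$. Finally, $u_x-u'_x=O(g^n)$. $\square$

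## 5. Integration by parts

The expansion rests on two formulas. The first removes one transverse component. The second removes one longitudinal factor.

**Lemma 5.1** (Transverse). *Let $A$ be a polynomial in $(\phi^1,\psi)$, and let $H=O(1)$ be $\mathcal G$-measurable. For every $n\ge0$,*
$$\langle A\,H\rangle=\sum_{j=0}^ng^j\big\langle(\mathcal I_jA)(\psi)\,H\big\rangle+O(g^{n+1}\|A\|).$$

**Lemma 5.2** (Longitudinal). *Let $P$ be a monomial in $\psi$. For every $n\ge0$,*
$$\begin{aligned}\langle\psi_xP\rangle={}&\sum_yG_s^\parallel(x-y)\langle\partial_yP\rangle\\&-\sum_{i=1}^ng^i\sum_y\varrho_s(x-y)\Big[\langle\mathcal I_{i+1}(Y_yP)\rangle-\langle\mathcal I_{i+1}Y_y\rangle\langle P\rangle\Big]+O(g^{n+1}/s).\end{aligned}$$

We regularize the Green's function as follows. Fix a smooth even function $\eta$ on $\mathbb R^d$, equal to one for $|x|\le1$ and to zero for $|x|\ge2$. For $R\ge4$ define $G_R$ and $w_R$ by
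$$G_R(x)=G(x)\,\eta(x/R),\qquad DG_R=\delta_0-w_R.$$
As shown in Appendix A, $w_R$ is supported in $|x|\le3R$, and
$$|w_R|\le CR^{-d},\quad\sum_x|\nabla w_R|\le\frac CR,\quad\sum_x|\nabla G_R|\le CR,\quad\sum_x|\nabla^2G_R|\le C\log R.\tag{5.1}$$

Let $\Phi_R$ be the functional given by Wick's rule with covariance $G_R$; its positivity is not needed. Define $[F]_R=\sum_jg^j[F]_{R,j}$ by (3.5) with $\Phi_R$ in place of $\Phi$. Then
$$[u_xF]_R=\sum_yG_R(x-y)\,[\partial_yF]_R-\sum_b\nabla_bG_R(x-\cdot)\,[V_bF]_R .\tag{5.2}$$
Indeed, restrict the bonds in (3.5) to a finite set and put $U=\sum_bU_b$. Then $[F]_R=\Phi_R(Fe^{-U})/\Phi_R(e^{-U})$ as a formal series, and (5.2) is Wick's rule. Since $G_R$ has finite range, each coefficient stabilizes as the set of bonds grows.

*Proof of Lemma 5.1.* We may suppose $g$ small, since otherwise the claim follows from the moment bounds.

**Step 1: gradient monomials.** Take $\log R=g^{-1/2}$. We claim that every monomial $F$ in the variables $\nabla_bu$ satisfies
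$$\mathsf EF=\sum_{j=0}^ng^j[F]_{R,j}+O(g^{(n+1)/2}),\qquad n\ge-1.\tag{5.3}$$

By the DLR equations, the law of $\theta_x$ given $\mathcal G$ and the other angles has density proportional to $\exp\sum_{y\sim x}r_xr_y\cos(\theta_x-\theta_y)$. Integration by parts on the circle gives, for finitely supported $f$,
$$\sum_b\nabla_bf\;\mathsf E(\mathsf j_bF)=\sum_xf_x\,\mathsf E\big(\Theta'(\theta_x)\,\partial_xF\big).$$
For a bond $b_0=(x_0,y_0)$ choose $f_x=G_R(y_0-x)-G_R(x_0-x)$. By (5.1),
$$\sum_b\nabla_bf\,\nabla_bu=\nabla_{b_0}u-\nabla_{b_0}(w_R*u)=\nabla_{b_0}u+O(1/R),\qquad\sum_b|\nabla_bf|\le Cg^{-1/2}.$$
Inserting (4.1), we obtain for $n\ge0$
$$\mathsf E(\nabla_{b_0}u\,F)=\mathsf E\Big(\sum_xf_x\,\partial_xF\Big)-\sum_{i=1}^ng^i\sum_b\nabla_bf\;\mathsf E(V_{b,i}F)+O(g^{n+1/2}).\tag{5.4}$$

We prove (5.3) by induction on $n$ and, for fixed $n$, on the degree. The case $n=-1$ is the moment bound, and degree zero is trivial.

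In (5.4), the expression $\sum_xf_x\partial_xF$ is a gradient polynomial of lower degree and bounded norm. We apply (5.3) to it at order $n$. In $\mathsf E(V_{b,i}F)$ we take the factors of $\zeta$ outside $\mathsf E$ and apply (5.3) at order $n-i$. After summation over $b$, the resulting error is
$$O\big(g^i\,g^{-1/2}\,g^{(n-i+1)/2}\big)=O(g^{(n+1)/2}),$$
because $i\ge1$. By (5.2), the main terms add up to $\sum_{j\le n}g^j[\nabla_{b_0}u\,F]_{R,j}$. This proves (5.3).

**Step 2: arbitrary monomials.** Let $F=u_{x_1}\cdots u_{x_l}$. We claim that
$$\mathsf EF=\sum_{j=0}^ng^j[F]_j+O(g^{n+1}).\tag{5.5}$$
Fix $q$. Let $\ell=g^{-\alpha}$, with $\alpha$ to be chosen, and note that $4\le\ell\le R$ for small $g$. Put
$$\tilde u_x=u_x-(w_\ell*u)_x=\sum_b\nabla_bG_\ell(x-\cdot)\,\nabla_bu,\qquad\tilde F=\tilde u_{x_1}\cdots\tilde u_{x_l}.$$
By Lemma 4.2 and Hölder's inequality, we can choose $\alpha\ge4(n+1)$ so large that $\|F-\tilde F\|_q\le Cg^{n+1}$.

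By (5.1), $\tilde F$ is a gradient polynomial of norm at most $C\ell^l$. Apply (5.3) at an order $n'\ge n$ so large that $\ell^lg^{(n'+1)/2}\le g^{n+1}$. This gives
$$\Big\|\mathsf EF-\sum_{j=0}^{n'}g^j[\tilde F]_{R,j}\Big\|_q\le Cg^{n+1}.$$
By Lemma A.1, replacing $[\tilde F]_{R,j}$ by $[F]_j$ costs at most $C\ell^{-1/4}\le Cg^{n+1}$. Since $\|[F]_j\|\le C$, the terms with $j>n$ can then be discarded. This proves (5.5).

**Step 3: return to $\psi$.** By Lemma 4.1, (5.5) and linearity,
$$\mathsf EA=\sum_{j=0}^ng^j(\mathcal K_jA)(\zeta)+O(g^{n+1}\|A\|).$$
Apply this formula also to each $(\mathcal I_jA)(\psi)$, and use (3.6). We get
$$\mathsf E\Big(A-\sum_{j=0}^ng^j(\mathcal I_jA)(\psi)\Big)=O(g^{n+1}\|A\|).$$
Multiplying by $H$ and averaging proves the lemma. $\square$

*Proof of Lemma 5.2.* Insert the second expression in (3.2) into $\langle\psi_xP\rangle$. The $N-1$ summands contribute equally, because $P$ is $O(N-1)$ invariant. Since $(N-1)g^2=1/s$, we have the exact identity
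$$2s\,\langle\psi_xP\rangle=-\frac1g\big(\langle Y_xP\rangle-\langle Y_x\rangle\langle P\rangle\big).$$
Expand $\langle Y_xP\rangle$ and $\langle Y_x\rangle$ to order $n+1$ by Lemma 5.1. Use Lemma 3.1 for the orders zero and one, noting that $\langle\mathcal I_1Y_x\rangle=\langle(K*\psi)_x\rangle=0$. The result is
$$\begin{aligned}\big\langle\big((2s+K)\psi\big)_xP\big\rangle={}&\sum_yB(x-y)\langle\partial_yP\rangle\\&-\sum_{i=1}^ng^i\Big[\langle\mathcal I_{i+1}(Y_xP)\rangle-\langle\mathcal I_{i+1}Y_x\rangle\langle P\rangle\Big]+O(g^{n+1}).\end{aligned}$$
Every term is a bounded function of $x$, and the error is uniform in $x$. Convolve with $\varrho_s$ and use (3.7). $\square$

## 6. Inductive expansion

### 6.1. The Gaussian limit and the magnetization to first order

In this subsection $\beta>W$ is fixed and $N\to\infty$, so that $g\to0$. We only need the case $n=0$ of the two lemmas.

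*Proof of Corollary 1.4.* Lemma 5.1 gives $\Gamma(0)=W+O(g)$, so $s\to t$ by (3.1). Consider a monomial in $\phi^1,\dots,\phi^m,\psi$. Up to $O(g)$, Lemma 5.1 integrates out $\phi^1$ by Wick's rule with covariance $G$. By permutation symmetry we can do the same with $\phi^2,\dots,\phi^m$ in turn.

Lemma 5.2 then shows that the moments of $\psi$ converge to those given by Wick's rule with covariance $G_t^\parallel$. Finally, $\chi=\psi+O(g)$, and Gaussian laws are determined by their moments. $\square$

We now compute the coefficient in Corollary 1.3. To avoid evaluating $\mathcal I_2$, we use the Ward identity behind Mermin's inequality [Me]. Integration by parts in $\theta_x$ reads $\langle\partial_{\theta_x}F\rangle=\langle M_xF\rangle$, where
$$M_x=\sum_{y\sim x}r_xr_y\sin(\theta_x-\theta_y)=\mu(D\phi^1)_x+T_x,\qquad T_x=\chi_x(D\phi^1)_x-\phi_x^1(D\chi)_x .$$
Put $\nu=\langle\phi_0^1\phi_e^1+\chi_0\chi_e\rangle\le2W$. The choices $F=\phi_y^1$ and $F=M_y$ give
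$$\langle M_x\phi^1_y\rangle=\mu\,\delta_{xy},\qquad\langle M_xM_y\rangle=(\mu^2+\nu)\,D(x-y).$$
By (1.1), $\Gamma$ has a spectral density $\hat\Gamma\le1/\varepsilon$. The spectral density $\mathcal S\ge0$ of $T=M-\mu D\phi^1$ therefore satisfies
$$0\le\mu^2(\varepsilon-\varepsilon^2\hat\Gamma)=\nu\varepsilon-\mathcal S\le2W\varepsilon.\tag{6.1}$$

By Corollary 1.4, the Fourier coefficients of $\nu\varepsilon-\mathcal S$ converge to those of
$$\big(G(e)+G_t^\parallel(e)\big)\varepsilon(p)-\int\frac{\big(\varepsilon(p-k)-\varepsilon(k)\big)^2}{\varepsilon(p-k)}\,\hat G_t^\parallel(k)\,dk.\tag{6.2}$$
For a function $f$ with the lattice symmetries, $f(e)\varepsilon(p)=\int\hat f(k)\big(\varepsilon(p-k)-\varepsilon(k)\big)dk$. Apply this to $G_t^\parallel$ and to $G$, and in the second case change $k$ to $p-k$. Then (6.2) becomes
$$\int\big(\varepsilon-\varepsilon^2\hat G_t^\parallel\big)(k)\Big[\frac1{\varepsilon(p-k)}-\frac1{\varepsilon(k)}\Big]dk=t\,\Sigma_t(p),$$
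because $\varepsilon-\varepsilon^2\hat G_t^\parallel=t\mathcal D_t$.

By (6.1), the functions $\mu^2(1-\varepsilon\hat\Gamma)$ take values in $[0,2W]$. They therefore converge weak-$*$ in $L^\infty$ to $t\Sigma_t/\varepsilon$. In particular,
$$0\le t\,\Sigma_t\le2W\varepsilon.\tag{6.3}$$
Testing against $1/\varepsilon\in L^1$ and using $\mu^2/N\to t$, we obtain $N(W-\Gamma(0))\to\int\Sigma_t/\varepsilon^2$.

Finally, the constraint gives
$$\mu^2-Nt=\big(W-\langle\chi_0^2\rangle\big)+(N-1)\big(W-\Gamma(0)\big).$$
The first bracket tends to $W-G_t^\parallel(0)=\int t\mathcal D_t/\varepsilon^2$. Hence $\mu^2-Nt\to\gamma(t)$. This is Corollary 1.3 with error $o(1/N)$. Theorem 1.2, applied to $F=S_0^N$, improves the error to $O(N^{-2})$.

### 6.2. The induction

**Proposition 6.1.** *Suppose $g\kappa\le1$. Let $A$ be a monomial in $\psi$ and the transverse components. There are functions $\omega_j(A;s)$, holomorphic in $\operatorname{Re}s>0$ and independent of $N$ and $\beta$, such that for every $n$*
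$$\langle A\rangle=\sum_{j=0}^ng^j\omega_j(A;s)+O\big((g\kappa)^{n+1}\big).\tag{6.4}$$
*They satisfy $|\omega_j(A;s)|\le C\kappa^j$, and vanish unless $j$ has the parity of the degree of $A$ in $\psi$.*

*Proof.* First let $A$ depend on $\psi$ only, and take $\omega_j$ from Definition 3.2. We use induction on $n\ge-1$ and then on the degree. The case $n=-1$ is the moment bound, and degree zero is trivial. At each stage (6.4) extends to polynomials, since the constants do not depend on the sites.

Apply Lemma 5.2 to $A=\psi_xP$. Expand $\langle\partial_yP\rangle$ to order $n$, which is allowed because its degree is lower. Expand the bracket multiplying $g^i$ to order $n-i$, using (3.9) to truncate the product of two series. By (3.7), this bracket contributes an error
$$O\big(g^i\kappa\,(g\kappa)^{n-i+1}\big)=O\big((g\kappa)^{n+1}\big).$$
The main terms are exactly those of (3.8).

For general $A$, remove the transverse components one at a time by Lemma 5.1 and permutation symmetry. This gives $\langle A\rangle=\sum_{i\le n}g^i\langle P_i\rangle+O(g^{n+1})$. Here the $P_i$ are polynomials in $\psi$ of bounded norm, independent of $N$ and $\beta$, and they obey the parity rule of Section 3.2. Set $\omega_j(A;s)=\sum_{i\le j}\omega_{j-i}(P_i;s)$. $\square$

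### 6.3. Proof of Theorem 1.2

Put $z=1/N$, $t_*=\min\{t,1\}$ and $\delta=z/t_*^3$. Assume first that $\delta\le c$, with $c=c(d,n,m)$ small. Then $Nt\ge1$. Since $s\ge t$,
$$g^2=\frac z{(1-z)s},\qquad(g\kappa)^2\le C\delta\le1.\tag{6.5}$$
We also regard $s$ and $z$ as complex variables in the domain
$$\Omega=\{(s,z):\ |s-t|<t/2,\ |z|<2c\,t_*^3\}.$$
There $g^2$ is defined by the first formula in (6.5), and $|g^2|\kappa^2\le1$.

**The observable.** Write
$$S_x^N=\sqrt{(1-z)s/\beta}\;\,g\phi_x^N,\qquad S_x\cdot S_y=S_x^NS_y^N+\frac z\beta\sum_{a<N}\phi_x^a\phi_y^a.$$
Multiply out $F$, and group the sums over components according to which indices coincide with each other or with $1,\dots,m$. By permutation symmetry, the terms in a group have the same expectation. Each sum carries a factor $z$, so the total weight of a group is a polynomial in $z$ and $1/\beta$.

Next expand each $g\phi^N_x$ in powers of $g\psi_x$ by Lemma 4.1, and apply Proposition 6.1 up to total order $2n+1$ in $g$. Every factor $\psi$ comes with a factor $g$, so only even powers of $g$ survive. Thus
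$$\langle F\rangle=\mathcal F(s,z)+O(\delta^{n+1}),\tag{6.6}$$
where $\mathcal F$ does not depend on $N$, and is holomorphic and bounded by $C$ on $\Omega$.

**The parameter $s$.** By (3.1), $s=t+\beta z/(1-z)-\langle Y_0\rangle$. In the expansion of $\langle Y_0\rangle$ given by Lemma 5.1, the terms of order zero and one vanish. Hence $\langle Y_0\rangle=O(g^2)$, and
$$|s-t|\le Ct\,z/t_*^2\le t/4 .$$
Expanding the terms of order at least two by Proposition 6.1, we get
$$s=t+\mathcal H(s,z)+O(t\,\delta^{n+1}),\qquad\mathcal H(s,z)=\frac{\beta z}{1-z}-\sum_{\substack{i\ge2,\ j\ge0\\i+j\le2n}}g^{i+j}\,\omega_j(\mathcal I_iY_0;s).\tag{6.7}$$
Again only even powers of $g$ occur. So $\mathcal H$ is holomorphic on $\Omega$, where $|\mathcal H|\le Ct|z|/t_*^2\le t/20$.

By Cauchy's estimate, $s\mapsto t+\mathcal H(s,z)$ is a contraction of the disc $|s-t|\le t/4$, with ratio at most $1/5$. Its fixed point $s_*(z)$ is a uniform limit of iterates, hence is holomorphic in $|z|<2c\,t_*^3$. By (6.7), the true value of $s$ satisfies $|s-s_*(z)|\le Ct\,\delta^{n+1}$.

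**Conclusion.** On that disc $|\partial_s\mathcal F|\le C/t$, so (6.6) gives
$$\langle F\rangle=\mathcal F(s_*(z),z)+O(\delta^{n+1}).$$
Let $f_j$ be the Taylor coefficients of $z\mapsto\mathcal F(s_*(z),z)$ at zero. Cauchy's estimates give $|f_j|\le Ct_*^{-3j}$ for $j\le n$, and a Taylor remainder $O(\delta^{n+1})$. This proves the theorem when $\delta\le c$.

If $\delta>c$, the claim follows from $|f_j|z^j\le C\delta^j$ and from $|\langle F\rangle|\le C$, which holds for all $\beta$ by (1.1). $\square$

## 7. The critical point

We prove Theorem 1.5, leaving the bounds on $\gamma(0)$ to Appendix B. The angle is no longer small, so we integrate by parts on the whole sphere. The a priori estimate now comes from the fact that (1.1) is almost saturated.

Let $\beta=W+O(1/N)$ and $Q_{xy}=\phi_x\cdot\phi_y/N$. By (1.1),
$$\bar\Gamma(x):=\langle Q_{0x}\rangle=\frac{\mu^2}N+\int e^{ipx}\,\xi(p)\,dp,\qquad0\le\xi\le1/\varepsilon .$$
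Since $\bar\Gamma(0)=\beta$,
$$\tau_N:=\mu^2-N(\beta-W)=N\int\Big(\frac1\varepsilon-\xi\Big)dp.\tag{7.1}$$
We must show that $\liminf\tau_N\ge\gamma(0)$. We may pass to a subsequence along which $\tau_N$ converges to a finite limit, so that $\mu$ is bounded. Further subsequences are taken without comment.

**Lemma 7.1.** *Uniformly in $x$ and $y$, one has $Q_{xy}=G(x-y)+O(N^{-1/2})$.*

*Proof.* Let $X$ be the centred version of $\phi_x\pm\phi_y$, and let $v_\pm=2W\pm2G(x-y)$. Integrating (1.1) against a Gaussian vector in $\mathbb R^N$ gives
$$\langle e^{\alpha|X|^2}\rangle\le(1-2\alpha v_\pm)^{-N/2}\qquad\text{for }\alpha\ge0\text{ with }2\alpha v_\pm<1.$$
With $\alpha=N^{-1/2}$, this shows that the positive part of $|X|^2-Nv_\pm$ is $O(\sqrt N)$. Centring changes the squared norm by $O(1)$, and
$$|\phi_x\pm\phi_y|^2-Nv_\pm=2N(\beta-W)\pm2N\big(Q_{xy}-G(x-y)\big).$$
The two signs give the two sides of the estimate. $\square$

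Let $\Pi_x$ be the projection onto the orthogonal complement of $\phi_x$. For an $\mathbb R^N$-valued function $X$ that is smooth in $\phi_x$, the DLR equations and the divergence theorem on the sphere give
$$\langle\operatorname{tr}(\Pi_x\,\partial_{\phi_x}X)\rangle=\langle Z_x\cdot X\rangle,\tag{7.2}$$
where
$$Z_x=\Pi_x(D\phi)_x+\frac{N-1}{N\beta}\,\phi_x=(D\phi)_x+\sigma_x\phi_x,\qquad \sigma_x=\frac{N-1-\phi_x\cdot(D\phi)_x}{N\beta}.$$
By Lemma 7.1 and $(DG)(0)=1$, we have $\sigma_x=O(N^{-1/2})$. So we may assume that $N\langle\sigma_0\sigma_x\rangle$ converges to a bounded positive definite function $\varsigma(x)$. Write $G_1=G(e)=W-1/(2d)$.

**Lemma 7.2.** *For some $c_0\ge0$, the spectral measure of $\varsigma$ is*
$$\Big(\frac{2+G_1\varepsilon}{W^2}-\mathcal D_0\Big)dp+c_0\delta_0 .$$

*Proof.* Let $v:\mathbb Z^d\to\mathbb R$ have a smooth Fourier transform that vanishes near zero. Define
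$$A(x,y)=\iint e^{ipx+iky}\,\frac{\hat v(p+k)}{\varepsilon(p)+\varepsilon(k)}\,dp\,dk .$$
The fraction is smooth, so $A$ is a real symmetric matrix that decays rapidly in both variables. Regarding $v$ as a diagonal matrix, we have
$$DA+AD=v,\qquad AG+GA=GvG,\qquad\operatorname{tr}A=0.$$
In particular, $a_x:=(AG)_{xx}$ equals $\frac12(B*v)_x$, so that $\hat v=\mathcal D_0\,\hat a$.

Apply (7.2) to $X=\sigma_y(A\phi)_x$, and sum over $x$. The constraint gives
$$\sum_x(D\phi)_x\cdot(A\phi)_x=\tfrac12\sum_xv_x|\phi_x|^2=0 .$$
So the right side equals $N\sum_x\langle\sigma_y\sigma_x(AQ)_{xx}\rangle$, which tends to $(\varsigma*a)_y$ by Lemma 7.1.

On the left side, the derivatives of $A\phi$ contribute a multiple of $\operatorname{tr}A=0$. Up to a constant, $\sigma_y=\beta^{-1}\sum_{y'\sim y}Q_{yy'}$. The left side is therefore the expectation of
$$\frac1\beta\sum_{y'\sim y}\Big[(AQ+QA)_{yy'}-\frac{Q_{yy'}}\beta\big((AQ)_{yy}+(AQ)_{y'y'}\big)\Big].$$
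In the limit we may replace $Q$ by $G$ and $\beta$ by $W$. We have
$$\sum_{y'\sim y}(GvG)_{yy'}=4d\,a_y-Wv_y,\qquad\sum_{y'\sim y}(a_y+a_{y'})=4d\,a_y-(Da)_y .$$
It follows that
$$\varsigma*a=\frac{2a+G_1Da}{W^2}-v .$$
Since $\hat B>0$ and $\hat v$ is arbitrary away from zero, this identifies the spectral measure away from zero. $\square$

*Proof of Theorem 1.5.* Taking $X=\phi_y$ in (7.2) gives $\langle Z_x\cdot\phi_y\rangle=(N-1)\delta_{xy}$.

Now take $X=Z_y$ with $y\ne x$. Then $\partial_{\phi_x}Z_y=D(x-y)\,\Pi_y$, and $\operatorname{tr}\Pi_x\Pi_y=N-2+(S_x\cdot S_y)^2$. Hence
$$\langle Z_x\cdot Z_y\rangle=D(x-y)\big(N-2+\langle(S_0\cdot S_e)^2\rangle\big).$$
Expanding the covariance of $\sigma\phi=Z-D\phi$, we get for $x\ne0$
$$N\big(D-D^2\bar\Gamma\big)(x)=\langle(S_0\cdot S_e)^2\rangle\,D(x)-N\langle\sigma_0\sigma_xQ_{0x}\rangle .$$

By Lemma 7.1, the right side tends to $(G_1/W)^2D(x)-\varsigma(x)G(x)$. For $x\neq0$ we have $D(x)G(x)=G_1D(x)$. By Lemma 7.2, the limit is therefore the Fourier coefficient at $x$ of $\Sigma_0-c_0/\varepsilon$.

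The left side is the Fourier coefficient of $\Xi_N:=N(\varepsilon-\varepsilon^2\xi)\ge0$. By (7.1), the measures $\Xi_N\,dp$ have bounded mass. They thus converge weakly, along a subsequence, to
$$\big(\Sigma_0+c_1-c_0/\varepsilon\big)\,dp$$
for some constant $c_1$. This measure is nonnegative, while $\Sigma_0$ is continuous and vanishes at zero. Hence $c_0=0$ and $c_1\ge0$.

For every $k>0$, (7.1) now gives
$$\lim\tau_N\ge\lim\int\Xi_N\min\{\varepsilon^{-2},k\}\,dp\ge\int\Sigma_0\min\{\varepsilon^{-2},k\}\,dp .$$
Since $\Sigma_0\ge0$ by Appendix B, letting $k\to\infty$ yields $\lim\tau_N\ge\gamma(0)$.

The last assertion of the theorem follows for $\beta\le W$, because the sequence $\beta_N$ was arbitrary. For $\beta>W$ it follows from Proposition 1.1. $\square$

## Appendix A. Gaussian estimates

Put $\eta_R=\eta(\cdot/R)$. The product rule gives
$$w_R(x)=G(x)\,\Delta\eta_R(x)+\sum_{y\sim x}\big(G(y)-G(x)\big)\big(\eta_R(y)-\eta_R(x)\big).$$
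This vanishes unless $R-1\le|x|\le2R+1$. By (2.1), $|w_R|\le CR^{-d}$ and $|\nabla w_R|\le CR^{-d-1}$. Moreover, $G_R$ satisfies (2.1) uniformly in $R$. These facts imply (5.1).

We also have
$$|w_\ell*\nabla^iG_R(x)|\le C(\ell+|x|)^{2-d-i},\qquad i=0,1.\tag{A.1}$$
For $|x|\ge6\ell$ this is immediate. Otherwise, sum (2.1) over a ball of radius $9\ell$ and multiply by $C\ell^{-d}$.

The next proof follows the path extraction of [GO, Appendix C].

**Lemma A.1.** *Let $F=u_{x_1}\cdots u_{x_l}$ and $\tilde F=\prod_i(u-w_\ell*u)_{x_i}$, with $4\le\ell\le R$. Then $[F]_j$ is a polynomial in $\zeta$ of degree at most $j$, and*
$$\|[F]_j\|\le C,\qquad\big\|[\tilde F]_{R,j}-[F]_j\big\|\le C\ell^{-1/4},$$
*where $C$ depends only on $d$, $j$ and $l$.*

*Proof.* The degree bound is clear from (3.4). Both quantities vanish for odd $l$, and $l=0$ is trivial. So let $l\ge2$ be even.

By Wick's rule, each coefficient is a finite sum over connected graphs. A graph has one root, carrying the $l$ external legs, and at most $j$ internal vertices. Each internal vertex is a monomial of some $U_b$, so it has positive even degree. The value of a graph is the sum, over the positions of the internal vertices, of a monomial in $\zeta$ times a product of covariances. It suffices to bound the sum of the absolute values of these products.

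Consider a line with $i\in\{0,1,2\}$ internal ends, and let $x$ be the difference of the positions of its ends. The line carries $i$ gradients. By (2.1) and (A.1), in both expansions it is bounded by
$$C(1+|x|)^{2-d-i}.$$
Since $G_R=G$ for $|x|\le R$, its two values differ by at most
$$C\ell^{-1/4}(1+|x|)^{2-d-i+1/4}.$$
We bound the difference of two products by changing one line at a time. So at most one line has the weaker exponent.

All degrees are even, so the graph has an Eulerian circuit. Cut this circuit at each visit to the root. We obtain paths that join two external legs and together visit every internal vertex. Summing independently over the position at each visit can only increase the sum.

A path with no internal vertex is bounded. Any other path gives a convolution of functions $(1+|x|)^{a_k-d}$. Here $a_k=1$ for the two end lines and $a_k=0$ for the others, except that one $a_k$ may be increased by $1/4$. Thus $\sum_ka_k\le9/4<d$.

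Choose exponents $p_k$ with $1-1/p_k>a_k/d$ and $\sum_k(1-1/p_k)=1$. The $k$-th function belongs to $\ell^{p_k}$. Young's inequality then bounds the convolution in $\ell^\infty$, uniformly in the external sites. $\square$

## Appendix B. The constant $\gamma(0)$

By (6.3), $\Sigma_t\ge0$ for $t>0$. Dominated convergence gives $\Sigma_0\ge0$.

Suppose that $\Sigma_0$ vanished identically. Since $G>0$, all Fourier coefficients of $\mathcal D_0=2/\hat B$ at $x\ne0$ would vanish. Then $\hat B$ would be constant, which contradicts $B(e)>0$. Hence $\gamma(0)>0$.

For finiteness, use evenness to write
$$\Sigma_0(p)=-\frac12\int\big[\mathcal D_0(k+p)-\mathcal D_0(k)\big]\Big[\frac1{\varepsilon(k+p)}-\frac1{\varepsilon(k)}\Big]dk .$$
The last bracket has $L^1$ norm at most $C|p|^{3/4}$, as one sees by splitting the integral at $|k|=2|p|$. Since $\mathcal D_0$ is bounded, $\Sigma_0(p)\le C|p|^{3/4}$. This makes $\Sigma_0/\varepsilon^2$ integrable when $d\ge4$.

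For $d=3$, write $\mathcal D_0=2\varepsilon/\hat K$, where $\hat K=\varepsilon\hat B$. Restricting the integral defining $\hat B$ to $|k|\le|p|$ gives $\hat K(p)\ge c|p|$. Also $\sum_x|x|^{1/2}J(x)<\infty$, so $\hat K$ is $\frac12$-Hölder. For $|k'|\le|k|$ we get
$$|\mathcal D_0(k)-\mathcal D_0(k')|\le\frac{2|\varepsilon(k)-\varepsilon(k')|}{\hat K(k)}+\frac{2\varepsilon(k')\,|\hat K(k)-\hat K(k')|}{\hat K(k)\hat K(k')}\le C|k-k'|^{1/2},$$
with distances measured on the torus. Therefore $\Sigma_0(p)\le C|p|^{5/4}$, and $\gamma(0)<\infty$. $\square$
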